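\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Reg}{\mathcal{R}}
\newcommand{\Nash}{\mathcal{N}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Bry}{Bry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[A comparison principle and canonical neighborhoods]{A comparison principle and canonical neighborhoods for Ricci flow in higher dimensions}
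\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every dimension $n\geq 4$ an ancient Ricci flow whose tangent flow at $-\infty$ is $\R\times S^{n-1}$ is the round neck, the Bryant soliton or Perelman's oval. No curvature condition is imposed, and the flow may a priori be singular. This yields canonical neighborhoods of neck singularities for closed Ricci flows in all dimensions. For the cylinders $\R^k\times S^m$, with $k$ arbitrary and $m$ above a universal constant, we prove that every smooth ancient flow with dominant linear mode is the Bryant soliton times $\R^{k-1}$. Both results rest on a comparison principle, which produces a $1$-Lipschitz map from the unknown flow onto the Bryant soliton.
\end{abstract}
\maketitle

\section{Introduction}

To continue a Ricci flow past a singularity one needs a description of the whole region where the curvature is large. In dimension 3 this is Perelman's canonical neighborhood theorem \cite{Per1,Per2}, which rests on the Hamilton-Ivey estimate. In higher dimensions there is no such estimate. Bamler's theory \cite{Bam1,Bam2,Bam3} provides tangent flows, but these do not see, for instance, the cap of a degenerate neck-pinch.\\

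Haslhofer \cite{Has} showed that in dimension 4 canonical neighborhoods of cylindrical singularities would follow from a classification of ancient asymptotically cylindrical flows. He conjectured that these are just the known $\kappa$-solutions, even though neither smoothness nor a curvature sign is assumed. Here, we study this problem in arbitrary dimension. We call a Ricci flow \emph{smooth} if it is connected and complete with bounded curvature on compact time intervals.

\begin{definition}[ancient neck flow]
A \emph{limit flow} is a metric flow $\X$ over $(-\infty,0]$ that arises as an $\mathbb{F}$-limit of pointed $n$-dimensional smooth Ricci flows with uniformly bounded Nash entropy, as in \cite{Bam3}. It is an \emph{ancient neck flow} if some tangent flow at $-\infty$ is the round shrinking neck $\R\times S^{n-1}$.
\end{definition}

\begin{theorem}[ancient neck flows]\label{thm_class}
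For $n\geq 4$, every ancient neck flow is, up to scaling and time shift, the round shrinking neck, the Bryant soliton, or Perelman's oval.
\end{theorem}

For $\kappa$-solutions with uniformly positive isotropic curvature this is due to Brendle-Naff \cite{BN} and Brendle-Daskalopoulos-Naff-Sesum \cite{BDNS}, and Hebbar \cite{Heb} removed the isotropic curvature assumption. Smooth steady gradient solitons were treated under pinching conditions by Zhao-Zhu \cite{ZZ} and Law \cite{Law}, and recently, using the positive mass theorem, by Chan-Lai \cite{CL}. Blowup limits of a general Ricci flow are not known in advance to belong to any of these classes. Theorem \ref{thm_class} does apply to them, and gives:

\begin{theorem}[canonical neighborhoods]\label{thm_can}
Let $(M^n,g_t)_{t\in[0,T)}$, $n\geq 4$, be a Ricci flow on a closed manifold, and let $x$ be a point of the singular time-slice at which some tangent flow is $\R\times S^{n-1}$. For every $\eps>0$ there is a $\delta>0$ such that all $y\in P(x,\delta)\cap(M\times[0,T))$ satisfy $R(y)>\eps^{-1}$, and the flow centered at $y$ and rescaled by $R(y)^{1/2}$ is $\eps$-close, in $C^{\lfloor 1/\eps\rfloor}$ on a backwards parabolic ball of radius $1/\eps$, to the round shrinking neck or to the Bryant soliton.
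\end{theorem}

Here, the singular time-slice is the one from \cite{Bam3}, and $P(x,\delta)$ is the parabolic neighborhood defined via the Wasserstein distance between conjugate heat kernels. This is the Ricci flow counterpart of the theorem of Choi-Haslhofer-Hershkovits-White \cite{CHH,CHHW} for mean curvature flow.\\

Next, consider the cylinders $\R^k\times S^m$. Bamler-Lai \cite{BL2} proved that a smooth ancient flow asymptotic to such a cylinder either equals it, or deviates from it to leading order by a linear or a quadratic function on $\R^k$. They also proved that if the linear mode is dominant, then after rescaling the flow has the following property.

\begin{definition}[Bryant end]
An ancient flow has a \emph{Bryant end} if there is an embedding of the region $\{r>r_0\}\subset(\R^{k-1}\times\Bry^{m+1})\times(-\infty,0)$ into its regular part, preserving time and worldlines, such that $|\bar\nabla^j(g-\bar g)|\leq C_je^{-c_jr}$ for all $j$. Here $\bar g$ is the model metric and $r$ is the distance from $\R^{k-1}\times\{\textrm{tip}\}$.
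\end{definition}

In contrast to mean curvature flow \cite{BL1}, they could not identify the remaining part of the flow without assuming nonnegative curvature, and they point to the lack of a comparison principle as the reason. We provide one.

\begin{theorem}[comparison principle]\label{thm_comp}
Consider a flow with a Bryant end that is either smooth, or is a limit flow with $k=1$. Then its regular part admits an ancient harmonic map flow $\Phi$ into $\Bry^{m+1}$ that is $1$-Lipschitz at all times. On the end, $\Phi$ converges to the projection exponentially in $r$, with all derivatives and uniformly in time.
\end{theorem}

\begin{theorem}[higher cylinders]\label{thm_lin}
Let $k\geq 1$ and $m\geq 1000$. Any smooth ancient flow with a Bryant end is isometric to $\R^{k-1}\times\Bry^{m+1}$. In particular, this holds for every smooth ancient flow that is asymptotic to $\R^k\times S^m$ with dominant linear mode.
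\end{theorem}

We have not optimized the constant. For $k\geq 2$ the cases of small $m$ and of dominant quadratic mode remain open, and with them the bubble-sheet case of Haslhofer's conjecture.\\

Let us outline the proofs. The difficulty is to exclude an exotic cap, which is only felt on the end at exponentially small order. For quotient-necks such caps exist, by Appleton \cite{App}. We start the harmonic map flow in the distant past from a map that collapses the unknown cap to the tip. That Lipschitz bounds propagate if the target is positively curved goes back to Bamler-Brendle \cite{BB} and Lee-Tam \cite{LT}. Theorem \ref{thm_comp} says that the cap is at least as large as the one of the model, so it remains to show that it is not larger. For Theorem \ref{thm_lin} we prove a monotonicity formula for the excess volume, based on a nonlinear version of the Harnack inequality of Chow-Hamilton \cite{ChH}. For Theorem \ref{thm_class} we show that some backwards limit is a possibly singular steady soliton, and use a gradient estimate in the spirit of Brendle's identity \cite{Bre}. The positive mass theorem is not used. The division into fast and slow flows follows \cite{CHH,BL2}. For smooth flows the asymptotic results of Section \ref{sec_fine} and Claim \ref{claim_exp} are essentially contained in \cite{BL2}. We give a gauge-free derivation, since we need them uniformly over singular flows.\\

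The paper is structured as follows. Section \ref{sec_comp} contains the proof of Theorem \ref{thm_comp} (comparison principle), and Section \ref{sec_lin} that of Theorem \ref{thm_lin} (higher cylinders). Sections \ref{sec_fine}--\ref{sec_slow} establish Theorem \ref{thm_class} (ancient neck flows) and Theorem \ref{thm_can} (canonical neighborhoods).

\section{The comparison principle}\label{sec_comp}

We write $\square=\partial_t-\Delta$, using Uhlenbeck's trick for tensors. We will use the following facts about limit flows, whose regular part we denote by $\Reg$, from \cite{Bam1,Bam2,Bam3}; see also \cite{FL1}. Fact (B2) holds for all smooth flows as well.
\begin{enumerate}[(B1)]
\item Limit flows with a uniform entropy bound form a compact class. The convergence is smooth on $\Reg$, and pseudolocality applies. Each $\Reg_t$ is connected and dense. The Nash entropy $\Nash_x(\tau)$ is monotone, passes to limits, and is constant only on shrinking solitons.
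\item The $W_1$-distance between two conjugate heat kernels $\nu_{x;t}$ does not increase backwards in time. With $\tau=\mathfrak{t}(x)-t$, the measure $\nu_{x;t}$ has Gaussian concentration at scale $\sqrt\tau$ about its $H_n$-centers, and $\int R\,d\nu_{x;t}\leq n/2\tau$. A worldline whose regularity scale is at least $c\sqrt\tau$ stays within $C\sqrt{\tau}$ of its $H_n$-centers.
\item The heat kernel is positive on $\Reg$ and represents all bounded solutions of $\square u=0$ on $\Reg$. Thus it is the minimal heat kernel, and supersolutions on $\Reg$ that are bounded below satisfy $u(x)\geq\int u\,d\nu_{x;t}$.
\item On a parabolically bounded set, the slices have finite volume, and for almost every $t$ there are cutoff functions $\eta_j\to1$ with compact support in $\Reg_t$ and $\int|\nabla\eta_j|^2\to0$ on that set. (The singular set has parabolic codimension 4.)
\item If a tangent flow at $x$ carries $n$ caloric functions with parallel orthonormal gradients, then it is $\R^n$, and $x\in\Reg$.
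\end{enumerate}

Quantities on the Bryant soliton $dr^2+F^2g_{S^m}$ carry a bar. Let $P$ be its Ricci tensor, with radial eigenvalue $p_0$ and orbital eigenvalue $p_1$. Let $\bar s\sim r$ be the potential vanishing at the tip, and $Y=\bar\nabla\bar s$. Then
\begin{equation}
\bar\nabla^2\bar s=P,\qquad \bar R+|Y|^2=1,\qquad \bar\square\bar s=-1 .
\end{equation}
The soliton ODE, see \cite[Chapter 1]{Chow}, gives $\bar R\sim m/2\bar s$ and
\begin{equation}\label{bryant}
|\bar\nabla^j\bar R|\leq C_j\bar R^{j+1},\qquad \overline{\sec}\geq c\bar R^2,\qquad p_0\leq C\bar R^2,\qquad 0\leq p_1-p_0\leq C|Y|^2 .
\end{equation}
In particular, $P\leq\bar R/m$. The following lemma will be applied on ends of bounded curvature.

\begin{lemma}[barriers]\label{lem_bar}
Let $\{\theta\geq\theta_0\}$ be an end of an ancient flow on which $\square\theta\to-1$ and $|\nabla\theta|\to1$ uniformly as $\theta\to\infty$. Let $0<a<1$ and $u\geq0$. Then $u=O(e^{-a\theta})$, provided that either
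\begin{enumerate}[(i)]
\item $\square u\leq o(1)u+O(e^{-a\theta})$ and $u=O(e^{-c\theta})$ for some $c\in(0,1)$, or
\item $\square u\leq(b+o(1))u/\theta+O(e^{-a\theta})$ and $u=O(\theta^{-b-1/2})$ for some $b>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\square e^{-a\theta}=(a-a^2+o(1))e^{-a\theta}$. In case (i) compare $u$ for $t\geq t_0$ with $Ce^{-a\theta}+Ce^{-c\theta-c'(t-t_0)}$. In case (ii) compare it with $Ce^{-a\theta}+(\eps+Ce^{-c'(t-t_0)})\theta^{-b-1/4}$ on $\{\theta\leq\theta_1(\eps)\}$, where $c'=c'(\eps)$. Now let $t_0\to-\infty$ and $\eps\to0$.
\end{proof}

For a harmonic map flow $\Phi$ between two Ricci flows we consider the following endomorphisms of the pulled back tangent bundle:
\[
A=d\Phi\, d\Phi^*,\quad H=I-A,\quad N_{ab}=\bar R_{acbd}H_{cd},\quad B_{ab}=\la\nabla d\Phi^a,\nabla d\Phi^b\ra .
\]
In the Bochner formula the Ricci curvature of the domain cancels, leaving $\square d\Phi=-Nd\Phi$. Hence
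\begin{equation}\label{evolH}
\square H=2B+NA+AN,\qquad \square(u\circ\Phi)=\bar\square u+\la\bar\nabla^2u,H\ra
\end{equation}
for any function $u$ on the target.

\begin{proof}[Proof of Theorem \ref{thm_comp}]
On the Bryant soliton we have
\begin{align*}
(\bar\square-2p_1)\bar R&=-2p_0(p_1-p_0)\geq-C\bar R^3,\\
(\bar\square-2p_1)\bar R^2&=(2/m+o(1))\bar R^3,\\
(\bar\square-2p_1)e^{-\bar s}&=(\bar R-2p_1)e^{-\bar s}>0 .
\end{align*}
So $q=\bar R+a\bar R^2+be^{-\bar s}$ satisfies $\bar\square q\geq2p_1q+c\bar R^3$ if $1\ll a\ll b$.

\begin{claim}[Lipschitz bound]\label{claim_lip}
For small $\eps>0$, the inequality $H\geq-\eps\, q\circ\Phi$ is preserved by the harmonic map flow from any smooth Ricci flow into the Bryant soliton. In particular, the harmonic map flow does not become singular.
\end{claim}

\begin{proof}
Let $\lambda$ be the lowest eigenvalue of $H$. Consider a point where $\lambda=-\eps q$, and set $H'=H+\eps q\geq0$. Since $H'$ annihilates the corresponding eigenvector, \eqref{bryant} and \eqref{evolH} give
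\begin{align*}
\square\lambda&\geq2(1+\eps q)\big(c\bar R^2\tr H'-\eps p_1q\big),\\
\square(q\circ\Phi)&\geq2p_1q+c\bar R^3-C\bar R^3(\tr H'+\eps q)
\end{align*}
in the barrier sense. Hence $\square(\lambda+\eps q)>0$. Where $\lambda+\eps q<0$, the same computation gives $\square(\lambda+\eps q)\geq-C|\lambda+\eps q|$ as long as $d\Phi$ is bounded. The claim follows from the maximum principle.
\end{proof}

Choose $r_1=r_1(\eps)$ so large that $|g-\bar g|\leq\eps\bar R/10$ for $r\geq r_1$. The crucial point is that $\int^\infty\bar R\,dr=\infty$. So there is a smooth function $\varrho(r)\leq r$ with $0\leq\varrho'\leq1+\eps\bar R/4$ that vanishes for $r\leq r_1$ and equals $r$ for large $r$. At a time $t_0$, map the point $(z,r,\vartheta)$ of the end to $(\varrho(r),\vartheta)$, and all other points to the tip. Since $F$ is increasing and $\bar R$ is decreasing, this map satisfies $H>-\eps q$. In the smooth case, Claim \ref{claim_lip} (Lipschitz bound) yields a solution $\Phi^{\eps,t_0}$ on $[t_0,0)$ with $H\geq-\eps q$.

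For a limit flow with $k=1$, we first modify $\varrho$ far out so that it returns to zero with slope at least $-1/2$. The initial map then equals the tip outside a compact subset of $\Reg_{t_0}$, so it can be transplanted to the approximating smooth flows. We solve there, pass to the limit, and move the modification to infinity. This gives $\Phi^{\eps,t_0}$ on $\Reg$.

To see the asymptotics, let $d$ be the distance between $\Phi^{\eps,t_0}$ and the projection $\pi$, which solves the equation up to errors $O(e^{-c\bar s})$. Let $u=\chi(\bar Rd^2)$, where $\bar R$ is evaluated at $\pi$, and $\chi$ is nondecreasing, equal to the identity on $[0,\delta]$, and constant on $[2\delta,\infty)$. The target has bounded geometry at scale $\bar R^{-1/2}$ and both maps are $2$-Lipschitz. So for small $\delta$ the Hessian comparison theorem gives
\[
\square d^2\leq C\bar Rd^2-2|\nabla d|^2+Ce^{-c\bar s}
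\]
where $\bar Rd^2\leq2\delta$. The gradient term absorbs $\la\nabla\bar R,\nabla d^2\ra$, and where $\bar Rd^2\geq\delta$ the terms involving $\chi''$ are bounded by $C\bar R\leq C'\bar Ru$. Thus $\square u\leq C\bar Ru+Ce^{-c\bar s}$. Since $u$ is bounded and vanishes initially for large $\bar s$, the barrier from Lemma \ref{lem_bar}(i) gives
\[
u\leq Ce^{-c\bar s}+C_\eps e^{-c\bar s-c'(t-t_0)},
\]
with $C$ independent of $\eps$. Letting $t_0\to-\infty$ and then $\eps\to0$ along subsequences, and using interior estimates, we obtain $\Phi$.
\end{proof}

We record that flows as in Theorem \ref{thm_comp} are orientable. Otherwise, the orientation cover (of the approximating flows, in the singular case) would contain two lifts of a point of the end at bounded distance. At time $t\ll0$ their worldlines would lie in different copies of the end, at distance at least $c|t|$. This contradicts (B2).

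\section{Rigidity for higher cylinders}\label{sec_lin}

The goal of this section is Theorem \ref{thm_lin} (higher cylinders).

\begin{proof}[Proof of Theorem \ref{thm_lin}]
Recall that $R\geq0$ on ancient flows. Fix a worldline in the end. Along it $\bar s\sim|t|$, and by (B2) every conjugate heat kernel concentrates within $O(\sqrt{|t|})$ of it as $t\to-\infty$.

We first extend the coordinates $\bar s$ and $\bar z\in\R^{k-1}$ of the end. Let $\bar u$ be $\bar s+t$ or a component of $\bar z$. Let $u_j$ solve the heat equation, with uniformly Lipschitz data at time $-j$ that agree with $\bar u$ up to a constant within distance $j^{2/3}$ of the worldline. For large $C$, the function $(|\nabla u_j-\nabla\bar u|-Ce^{-c\bar s})_+$ extends by zero to a bounded subsolution, so it tends to zero as $j\to\infty$. In the limit, the space and time derivatives of $u-\bar u$ decay exponentially. Adjusting constants, we obtain Lipschitz functions $s$ and $z$ with $\square s=-1$ and $\square z=0$ that are exponentially asymptotic to $\bar s$ and $\bar z$.

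From now on $\Phi$ denotes the map into $\R^{k-1}\times\Bry^{m+1}$ whose components are $z$ and the map from Theorem \ref{thm_comp} (comparison principle). Note that $N\geq0$, since $N$ only involves the second component. Set
\begin{gather*}
h=\Ric-\nabla^2s,\qquad Z=R-2\Delta s-|\nabla s|^2+1,\\
W=\partial_t\Phi+d\Phi(\nabla s)-Y .
\end{gather*}

\begin{claim}[Harnack inequality]\label{claim_harnack}
We have $\MM:=\left(\begin{smallmatrix}Z&W^*\\ W&H\end{smallmatrix}\right)\geq0$.
\end{claim}

\begin{proof}
The standard evolution equations for $R$, $\Delta s$ and $|\nabla s|^2$ give
\begin{equation}\label{evolZ}
\square Z=2|h|^2 .
\end{equation}
Differentiating the harmonic map flow in time, we get
\[
\square\,\partial_t\Phi^a=-(N\partial_t\Phi)^a+2\la\Ric,\nabla d\Phi^a\ra+H_{cd}(2\bar\nabla_cP_{da}-\bar\nabla_aP_{cd}).
\]
Moreover, $\square(d\Phi(\nabla s))=-Nd\Phi(\nabla s)-2\la\nabla^2s,\nabla d\Phi\ra$ and $\square Y^a=H_{cd}\bar\nabla_cP_{da}$. By the Ricci identity $H_{cd}(\bar\nabla_cP_{da}-\bar\nabla_aP_{cd})=(NY)^a$. Therefore $\square W=2\la h,\nabla d\Phi\ra-NW$. With $\tilde N=\mathrm{diag}(0,N)$ this shows
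\[
\square\MM=2\,\mathrm{Gram}(h,\nabla d\Phi)+2\tilde N-\tilde N\MM-\MM\tilde N .
\]
So the negative part $\mu$ of the lowest eigenvalue of $\MM$ is a subsolution. We have $\mu\leq C(1+|\Delta s|+|\partial_t\Phi|)$, and $\mu\to0$ as $\bar s\to\infty$. Since $|\nabla s|^2+|d\Phi|^2$ is bounded, its evolution equation shows that $\int(|\nabla^2s|^2+|\nabla d\Phi|^2)\,d\nu_{x;t}$ is integrable in $t$. Hence $\int\mu\,d\nu_{x;t}\to0$ along a sequence $t\to-\infty$, and $\mu(x)=0$.
\end{proof}

Let $u=\tr H\geq0$. Fix $S$ so that $u<1$ on $\{\bar s>S\}$, and call the complement of this region the cap.

\begin{claim}[bounded cap]\label{claim_cap}
On the cap we have $R\geq c$ and $\bar s\circ\Phi\leq C$, and its intersection with any set $\{|z-z_0|\leq1\}$ has volume at most $C$, uniformly in time.
\end{claim}

\begin{proof}
For $x$ in the cap at time $t$, choose $\tau$ with $\nu_{x;t-\tau}(\{\bar s>S+1\})=1/2$. By concentration, mass at least $1/4$ lies in $\{S+1<\bar s<S+1+C\sqrt\tau\}$, where $R\geq c/(1+\sqrt\tau)$. Since $\int R\,d\nu\leq n/2\tau$, this gives $\tau\leq\tau_0$. As the end has bounded geometry, and $z$ is caloric and Lipschitz, it follows that $\nu_{x;t-\tau_0-1}$ gives mass at least $c$ to $\{S\leq\bar s\leq C,\ |z-z(x)|\leq C\}$. The three assertions now follow from $\square R\geq0$, from $\square(\bar s\circ\Phi)\leq0$ and concentration, and from the fact that the integral of the heat kernel over $x$ is at most 1 when $R\geq0$.
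\end{proof}

Let $V=\nabla(s-\bar s\circ\Phi)$. Far out on the end $\Phi$ is almost isometric, so $|\nabla d\Phi|^2\leq C|\nabla H|^2\leq o(1)u$, where we used that $H\geq0$ has small second derivatives. Hence $\square u\leq o(1)u$. Applying Lemma \ref{lem_bar}(i) to $u$ and then to $|s-\bar s\circ\Phi|$, and interpolating, we infer that
\begin{equation}\label{decay}
|H|+|\nabla d\Phi|+|V|\leq Ce^{-\bar s/4}.
\end{equation}
Write $\MM[X]=Z+2\la W,X\ra+H(X,X)$. Using $\partial_t\Phi=W+HY-d\Phi(V)$ and $\Div V=\Delta s-\la P,A\ra-\la Y,\partial_t\Phi\ra$, the definition of $Z$ takes the form
\begin{equation}\label{scal}
R=2\Div V+|V|^2+\bar R-2\la P,H\ra+\MM[Y].
\end{equation}

We can now introduce the excess volume. Let $J$ be the Jacobian of $\Phi$, oriented to be positive far out on the end, and note that $|J|=\sqrt{\det A}\leq e^{-u/2}$. Set
\[
\xi=(1+u/4)^{-1/2},\qquad f=\alpha\bar s-\eps\sqrt{1+|\bar z|^2},\qquad w=e^f,
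\]
where $\alpha=1/20$, and $\eps>0$ is small. We regard $f$ and $w$ as functions on the target, and compose them with $\Phi$ without changing notation. By Claim \ref{claim_cap} (bounded cap) and \eqref{decay}, the nonnegative function
\[
D(t)=\int w\,(\xi^2-J)\,dg_t
\]
is bounded on $(-\infty,0)$.

\begin{claim}[monotonicity]\label{claim_mon}
For small $\eps$ there is a $c>0$ with $D'\leq-cD$.
\end{claim}

\begin{proof}
Write $\simeq$ for equality up to a divergence, and let
\[
\Lambda=\bar R-(w_t+\bar\Delta w)/w=(1-\alpha)(\bar R+\alpha|Y|^2)+O(\eps).
\]
Since the pullback of forms commutes with the exterior derivative,
\begin{equation}\label{jac}
(\partial_t-R)(wJ)\simeq-\Lambda wJ .
\end{equation}
Using $\Delta w=\la\bar\nabla^2w,A\ra+\la\bar\nabla w,\partial_t\Phi\ra$, for any function $\phi$ we have the two formulas
\begin{align}
(\partial_t-R)(w\phi)&\simeq\phi\big(w_t+\la\bar\nabla^2w,A\ra+2\la\bar\nabla w,\partial_t\Phi\ra-Rw\big)+w\square\phi\label{first}\\
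&\simeq\phi\big(w_t-\la\bar\nabla^2w,A\ra-Rw\big)-2\la\nabla w,\nabla\phi\ra+w\square\phi.\label{second}
\end{align}
We will use the first one, together with \eqref{scal}, where $u$ is moderate, and the second one where $u$ is large. To this end, let
\[
\psi=\min\big\{\xi,\tfrac13(4\xi-6^{-1/2})_+\big\}.
\]
Then $\psi=\xi$ for $u\leq20$, $\psi=0$ for $u\geq380$, and $|\nabla\psi|\leq\frac43|\nabla\xi|$. By \eqref{scal},
\begin{multline*}
2\la\bar\nabla f,\partial_t\Phi\ra-R=-2w^{-1}\Div(wV)-|V|^2-\bar R+2\la P,H\ra\\
+H(\bar\nabla f,\bar\nabla f)-\MM[Y-\bar\nabla f].
\end{multline*}
Insert this in \eqref{first} with $\phi=\psi^2$, discard the last term by Claim \ref{claim_harnack} (Harnack inequality), and use $2\la\nabla\psi^2,V\ra-\psi^2|V|^2\leq4|\nabla\psi|^2$. Then add \eqref{second} with $\phi=\xi^2-\psi^2$, and subtract \eqref{jac}. The discarded divergences add up to that of the vector field
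\[
w\nabla\xi^2+(\xi^2-2\psi^2)\nabla w-2w\psi^2V-\adj(d\Phi)(w\,\partial_t\Phi-\bar\nabla w),
\]
which is integrable by \eqref{decay} and Claim \ref{claim_cap} (bounded cap). Since $\square u\geq0$, we have $\square\xi^2\leq-8|\nabla\xi|^2$. Hence the gradient terms satisfy
\[
\square\xi^2+4|\nabla\psi|^2-2\la\nabla f,\nabla(\xi^2-\psi^2)\ra\leq5\xi^2|\nabla f|^21_{\{u\geq20\}} .
\]
Altogether, with $\Gamma=|Y|^2+\la P,A\ra\leq1$, we obtain $D'\leq\int w\,\mathcal{I}\,dg_t$, where
\begin{multline*}
\mathcal{I}=-\Lambda(\psi^2-J)+\psi^2\big(2\bar R/m+\eps\big)u\\
-(\xi^2-\psi^2)(\alpha\Gamma+R-C\eps)+5\xi^2(\alpha^2|Y|^2+\eps^2)1_{\{u\geq20\}} .
\end{multline*}

If $u<20$, then $\xi^2-J\geq\xi^2(1-e^{-u/4})\geq\xi^2u/21$. Since $m\geq1000$, this gives $\mathcal{I}\leq-\frac12\Lambda(\xi^2-J)$.

Now let $u\geq20$. Where $\psi\neq0$ we have $2u/m\leq0.76$, so $\Lambda-2\bar Ru/m\geq\frac\alpha2\Gamma+\frac\alpha4$. To estimate $J$, work in an eigenbasis of $P$. Since $P\leq\bar R/m$ and $A_{aa}\leq1$, the weighted arithmetic-geometric mean inequality and Hadamard's inequality give
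\[
\la P,A\ra\geq\bar R\prod_aA_{aa}^{1/m}\geq\bar R|J|^{2/m}.
\]
Hence $\Lambda J\leq\Gamma e^{-u/3}+C\eps\leq\frac\alpha4\Gamma\xi^2+C\eps$. Since also $5\alpha^2=\alpha/4$, we get
\[
\mathcal{I}\leq-\tfrac\alpha4\psi^2-R(\xi^2-\psi^2)+C\eps .
\]
Here $R\geq c$ by Claim \ref{claim_cap} (bounded cap), and $u\leq n$. So $\mathcal{I}\leq-c$ if $\eps$ is small. This proves the claim.
\end{proof}

Since $D$ is bounded, Claim \ref{claim_mon} (monotonicity) forces $D\equiv0$, and thus $H\equiv0$. So $\Phi$ is a local isometry from a complete manifold to a simply connected one, and hence an isometry.
\end{proof}

\section{Fine neck analysis}\label{sec_fine}

From now on $m=n-1\geq3$, and $\X$ is an ancient neck flow. We use that the neck is isolated among the shrinking solitons that arise as limit flows. This is due to Li-Wang \cite{LW} and Colding-Minicozzi \cite{CM}; for singular solitons see \cite{FL2,BL2}. Fix a small $\delta_0>0$, and define the \emph{cylindrical scale}
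\[
\rho(x)=\inf\{r>0:\Nash_x(r^2)\leq\Nash_{\mathrm{neck}}+\delta_0\}.
\]

At regular points with $R>0$, let $\omega$ be the distance of $\Rm/R$ from the set of its values on the neck, plus $R^{-3/2}|\nabla\Rm|$, truncated at 1. Elsewhere set $\omega=1$. Where $\omega$ is small, let $\lambda$ be the lowest Ricci eigenvalue, $e$ a unit eigenvector, and $g_S=g-e\otimes e$. Set
\[
v=\lambda/R,\qquad \theta=m/(2R-4\lambda),
\]
and let $E$ be the component of $\Rm$ orthogonal to the curvature tensors that are invariant under the stabilizer $\mathrm{O}_m$ of $e$. On the neck, $\theta$ is the time until extinction. Denoting by $q(t)$ the worldline of $q$, we define
\[
\hat\omega(q)=\sup_{q'\in\X_{\mathfrak{t}(q)}}\omega(q')e^{-d(q,q')/\sqrt{\theta(q)}},\qquad \Omega(q)=\sup_{t\leq\mathfrak{t}(q)}\hat\omega(q(t)),
\]
with $\Omega(q)=1$ if this is not defined. We write $q_a$ for the point on the worldline where $\theta=a\theta(q)$. If $\Omega$ vanishes somewhere, then $\X$ is the neck.

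\begin{lemma}[cylindrical scale]\label{lem_scale}
The ancient neck flows with $\rho=1$ at the base point form a compact class. For every $\delta>0$ there is a $C$ such that, whenever $r>C\rho(x)$, there is a point $q$ at time $\mathfrak{t}(x)-r^2$, within $C_nr$ of an $H_n$-center of $x$, with $\Omega(q)\leq\delta$ and $r^2/2\leq\theta(q)\leq2r^2$.
\end{lemma}

\begin{proof}
Above the scale $\rho(x)$ the entropy varies by at most $\delta_0$. So at every scale $r>C\rho(x)$ the flow is close to a soliton. This soliton is the neck for some large $r$, hence by continuity and isolatedness for all such $r$. This property passes to limits, which proves compactness. By Dini's theorem $\Nash_x(r^2)\to\Nash_{\mathrm{neck}}$ uniformly as $r/\rho(x)\to\infty$, so the closeness to the neck improves uniformly. Finally, the $H_n$-centers of the neck are static. So, by induction over dyadic scales, a worldline that starts near an $H_n$-center of $x$ stays near the $H_n$-centers at all earlier times.
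\end{proof}

Let $Q$ be the reaction term in $\square\Rm=Q(\Rm)$, and consider its linearization at a neck of radius 1, with the index $0$ standing for $e$. It acts on the components $R_{ijkl}$ by $S\mapsto2\Ric(S)\wedge g_S$, on $T_{ij}=R_{i0j0}$ by $T\mapsto2(\tr T)g_S-2T$, and sends $R_{ijk0}$ to $2(\delta_{ik}\Ric_{j0}-\delta_{jk}\Ric_{i0})$. So on the complement of the $\mathrm{O}_m$-invariant tensors its eigenvalues are at most $2(m-2)$, except for the eigenvalue $2(m-1)=1/\theta$ of the component $\Ric_{i0}$. The latter vanishes by our choice of $e$. It follows that
\begin{equation}\label{evol}
\begin{gathered}
\square\theta=-1+O(\omega^2),\qquad |\square v|+|\square e|=O(\omega^2/\theta),\\
\square|E/R|\leq-\frac{|E/R|}{(m-1)\theta}+O(\omega^2/\theta).
\end{gathered}
\end{equation}
The errors are quadratic in $v$, $E$ and $\nabla\Rm$, so they can be differentiated. Moreover, since $m\geq3$, the second Bianchi identity gives
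\begin{equation}\label{bianchi}
\frac{|\nabla\theta-e(\theta)e|}{\theta}+\Big|\nabla e-\frac{e(\theta)}{2\theta}g_S\Big|\leq C\theta\big(|\nabla E|+|\nabla\lambda|\big)+C\omega^2\theta^{-1/2}.
\end{equation}

\begin{lemma}[linearization]\label{lem_lin}
Let $q_i\in\X^i$ satisfy $0<\Omega_i:=\Omega(q_i)\to0$, and normalize so that $\theta(q_i)=1$ and $\mathfrak{t}(q_i)=-1$. Then the flows converge to the neck on $(-\infty,0)$. For every $\eta>0$, on compact time intervals we have $\omega\leq C\Omega_ie^{\eta d}$, where $d$ is the distance from $q_i(t)$, with similar bounds for derivatives when $d\leq|\log\Omega_i|$. Along a subsequence,
\[
\Omega_i^{-1}\nabla\theta\to(c_1+c_2z)\partial_z,\qquad \Omega_i^{-1}v\to-c_2,\qquad \Omega_i^{-1}E\to0
\]
smoothly for some constants $c_1,c_2$, and $\lim\Omega_i^{-1}\hat\omega(q_i(t))$ is comparable to $|c_1||t|^{-1/2}+|c_2|$.
\end{lemma}

Here and below, statements about later times refer to times at which the flow is defined.

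\begin{proof}
Fix $t_0\leq-1$. Consider the tube on which $\Omega_i\exp(d/\sqrt{\theta(q_i(t_0))})\leq\eps_1$ at time $t_0$. There $\omega\leq\eps_1$, and integrating the bound for $\nabla R$ shows that $R$ is constant up to a factor $1+O(\eps_1)$. By pseudolocality, after shortening by a bounded amount the tube stays close to the neck on any given compact time interval, if $\eps_1$ is small. Since $Q$ is tangent to the cone of neck curvature tensors, $\sigma=\lambda^2+|E|^2+|\nabla\Rm|^2$ satisfies $\square\sigma\leq C\sigma$ there. A hyperbolic cosine of the axial coordinate is a barrier, and gives $\omega\leq C\Omega_i\exp(2d/\sqrt{|t_0|})$. Outside the tube this bound is trivial. Since $t_0$ is arbitrary, the growth bounds follow.

So we can pass to limits of $\Omega_i^{-1}(E/R,\,v,\,\nabla\theta/\sqrt\theta)$. For $t\leq-1$ they are bounded by $C\exp(C|z|/\sqrt{|t|})$, and they satisfy \eqref{evol} and \eqref{bianchi} without the quadratic errors. By the heat kernel representation, the limit of $E$ vanishes and the limit of $v$ is constant. Then, by \eqref{bianchi}, the limit of $\nabla\theta$ is a multiple of $\partial_z$. It is caloric and grows at most like $\sqrt{|t|}$, so it equals $(c_1+c_2z)\partial_z$. The identity $\lambda=\Div(\nabla_ee)-e(\Div e)-\tr(\nabla e)^2$ shows that the limit of $v$ is $-c_2$. The last assertion follows, because for small $\eta$ the supremum defining $\hat\omega$ gets no contribution from infinity.
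\end{proof}

\begin{lemma}[persistence of the linear mode]\label{lem_three}
There are constants $L,\delta,c>0$ such that if $0<\Omega(q)\leq\delta$ and
\begin{equation}\label{doubling}
\Omega(q_L)\leq L^{-1/5}\Omega(q),
\end{equation}
then $\Omega(q)\leq L^{-2/5}\Omega(q_{1/L})$, and $|e(\theta)|\geq c\,\Omega\sqrt\theta$ between $q$ and $q_{1/L}$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem_lin} (linearization) to counterexamples with $\delta\to0$. By \eqref{doubling} we have $|c_2|\leq CL^{-1/5}$, and the supremum defining $\Omega(q)$ is attained between $q_L$ and $q$. For large $L$ this gives $c\leq|c_1|\leq C$, and both assertions follow.
\end{proof}

Suppose that $\X$ is not the neck. We call it \emph{fast} if \eqref{doubling} holds at arbitrarily negative times on some worldline with $\Omega\leq\delta$, and \emph{slow} otherwise. By (B2) any two such worldlines are within $C_n\sqrt{|t|}$ of each other for $t\ll0$, so by Lemma \ref{lem_lin} (linearization) their values of $\Omega$ are comparable. In the slow case $\Omega(q(t))\geq c|t|^{-1/5}$. In the fast case, iterating Lemma \ref{lem_three} gives $\Omega=O(|t|^{-2/5})$ on one, and hence on every, such worldline. So \eqref{doubling} holds at arbitrarily negative times on all of them, and for every $q$ with $\Omega(q)\leq\delta$ we obtain
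\begin{equation}\label{fast}
\Omega(q_a)\leq Ca^{-2/5}\Omega(q)\quad(a\geq1),\qquad |e(\theta)|(q)\geq c\,\Omega(q)\sqrt{\theta(q)},
\end{equation}
with dimensional constants.

Below, we integrate \eqref{evol} against $\chi\,d\nu_{q;t}$, where $\chi$ cuts off at distance $|\log\Omega|\sqrt\theta$ from $q(t)$. By Gaussian concentration and the growth bounds of Lemma \ref{lem_lin}, the terms $O(\omega^2)$ integrate to $O(\Omega^2)$, and the cutoff only causes errors of relative size $O(\Omega^{10})$.

\section{Fast flows}\label{sec_fast}

This section treats the first of the two alternatives.

\begin{proposition}[fast flows]\label{prop_fast}
Every fast ancient neck flow is a Bryant soliton.
\end{proposition}

\begin{proof}
We begin by constructing an approximate soliton potential. At time $-j$ choose a function supported in the neck region, with $|\nabla z_j|\leq1$ and $|\nabla^2z_j|=o(1)$, such that $\nabla z_j=e+o(1)$ on a tube of length much larger than $\sqrt j$. Evolve it by the heat equation, normalize by a constant, and pass to a limit $z$. Set $s=z-t$, and define $h$ and $Z$ as in Section \ref{sec_lin}. By \eqref{evolZ} and the maximum principle on the approximating flows,
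\[
\square s=-1,\qquad|\nabla s|\leq1,\qquad Z\geq0 .
\]
Integrating \eqref{evol} with the help of \eqref{fast}, at all points with $\Omega\leq\delta$ we get
\begin{equation}\label{quad}
|v|+|E/R|+|\nabla s-e|\leq C\Omega^2,\qquad|e(\theta)-b|\leq C\Omega^2\sqrt\theta,
\end{equation}
where $b=\lim_{t\to-\infty}\int\chi e(\theta)\,d\nu_{q;t}$. The gradient of this integrand tends to zero, so by (B2) the number $b$ does not depend on $q$. By \eqref{fast} it is not zero. After rescaling, and possibly reversing $e$ and $z$, we have $b=1$. Decreasing $\delta$, we see that $\Omega$ is comparable to $\theta^{-1/2}$ on $\{\Omega\leq\delta\}$. Now \eqref{bianchi}, \eqref{quad} and interior estimates give
\begin{equation}\label{poly}
\square\theta=-1+O(\theta^{-1}),\qquad\nabla\theta=e+O(\theta^{-1/2}),\qquad h=O(\theta^{-3/2}).
\end{equation}

Thus, for large $\theta_0$, each slice of $\U=\{\Omega\leq\delta,\ \theta\geq\theta_0\}$ is a union of half-infinite necks with boundary $\{\theta=\theta_0\}$. There is only one of them, because any two worldlines in $\U$ lie on a common neck for $t\ll0$, and the segment between them persists. We call $\X\setminus\U$ the cap.

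The cylindrical scale is bounded on the cap. Indeed, if $\rho(x_i)\to\infty$, then the points $q_i$ from Lemma \ref{lem_scale} (cylindrical scale) satisfy $\theta(q_i)\to\infty$, hence $\Omega(q_i)\to0$. So the flows rescaled by $\rho(x_i)^{-1}$ converge to the neck. Its base point has $\rho=1$ and is therefore regular, so $x_i\in\U$ for large $i$. Using Lemma \ref{lem_scale} again, we conclude that
\begin{equation}\label{cap}
\nu_{x;\mathfrak{t}(x)-C_1}\big(\U\cap\{\theta\leq C_2\}\big)\geq1/2\qquad\textrm{for all $x$ in the cap.}
\end{equation}
In particular, over bounded time intervals the cap is parabolically bounded, and on the cap $|s|\leq C$ and $R\geq c$.

Let $G=|\nabla s|^2$ and $\n=\nabla s/\sqrt G$. Write $|Y|^2=U(\bar s)$ on the Bryant soliton, and set
\[
\gamma=U^{-1}(G)-s .
\]

\begin{claim}[exponential asymptotics]\label{claim_exp}
We have $|h|+Z=O(e^{-a\theta})$ for every $a<1$. After adding a constant to $s$, we have $\gamma=O(e^{-cs})$, and the slices of $\U$ are exponentially asymptotic to the Bryant soliton. These estimates hold with all derivatives, uniformly in time.
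\end{claim}

\begin{proof}
The tensor $h$ solves the Lichnerowicz heat equation, so $\square|h|\leq(1+o(1))|h|/\theta$. By \eqref{poly}, Lemma \ref{lem_bar}(ii) applies. The Bianchi identity reads
\begin{equation}\label{bianchiZ}
\Div h+h(\nabla s)=\tfrac12\nabla Z,
\end{equation}
and $Z\to0$ as $\theta\to\infty$. This gives the bound for $Z$. Here and below, derivative bounds follow by interpolation.

Next, write $\Rm=\beta_0\,g\wedge g+\beta\,\n^2\wedge g+E'$, with $E'$ orthogonal to the first two terms. By \eqref{quad} we have $E'=O(\theta^{-2})$. Since $\nabla^2s=\Ric-h$, up to errors $O(|E'|+|h|)$ the tensor $\nabla\n$ is a multiple of $g-\n^2$ of size $O(1/\theta)$, and $\nabla G$ is parallel to $\n$. By the second Bianchi identity, the part of $\nabla\beta$ orthogonal to $\n$ is $O(|\nabla E'|+(|E'|+|h|)/\theta)$. Since $\square\nabla s=0$, it follows that
\[
|\la\square(\beta\,\n^2\wedge g),E'\ra|\leq C|E'|\big(\theta^{-1}|\nabla E'|+\theta^{-2}(|E'|+|h|)\big).
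\]
Together with the eigenvalues of the linearization of $Q$, this yields
\[
\square|E'|^2\leq(2+o(1))|E'|^2/\theta+O(e^{-\theta/2}).
\]
So $E'$ decays exponentially by Lemma \ref{lem_bar}(ii).

Consequently, up to exponentially small errors, the soliton identities
\begin{equation}\label{soliton}
\Delta s=1-G,\qquad \tfrac12\big(\Delta G+\la\nabla s,\nabla G\ra\big)=|\nabla^2s|^2
\end{equation}
hold, the level sets of $s$ are umbilic, $G$ is constant on them, and $\partial_t+\nabla s$ annihilates $s$ and $G$. Evaluate $p_0=U'/2$ and $p_1$ at $U^{-1}(G)$, and let a dot denote differentiation along $\nabla s/G$. Then $\nabla^2s(\n,\n)=p_0(1+\dot\gamma)$, so $\dot\gamma$ is bounded by \eqref{quad}. Subtracting from \eqref{soliton} its Bryant version $p_0+p_0'U=p_0^2+mp_1^2$, we find
\[
\ddot\gamma=-(1+O(1/\theta))\dot\gamma+O(e^{-c\theta}).
\]
Hence all space and time derivatives of $\gamma$ decay exponentially, and $\gamma$ converges to a constant, which we normalize to be zero. In particular, $s\sim\theta$. The lapse and the second fundamental form of the level sets now agree with those of the Bryant soliton up to $O(e^{-cs})$. So their metrics, divided by $F^2$, converge exponentially, and the limit is the unit sphere since $\omega\to0$.
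\end{proof}

\begin{claim}[soliton limit]\label{claim_sol}
There are times $t_i\to-\infty$ such that the shifted flows, based on a fixed level set of $s$, converge to a limit flow on which $h\equiv0$ and $Z\equiv0$.
\end{claim}

\begin{proof}
Set $w=(1-G-\Delta s)/\sqrt G$, so that $Z=\tr h+\sqrt Gw$. For a function $u$ on $\U$, let $[u]$ denote its mean over a level set of $s$ and over $t\in[-2j,-j]$, in the limit along a suitable sequence $j\to\infty$. We view $[u]$ as a function of the radial coordinate $r$ of the Bryant soliton. Let $y=|Y|$ and $\kappa=mF_r/F$, and write $\approx$ for equality up to $O(e^{-(1+c)s})$. By Claim \ref{claim_exp} (exponential asymptotics), in expressions that are linear in $h$, $Z$ and $w$ we may replace all coefficients by their Bryant values.

The vector field $\partial_t+\nabla s+w\n$ preserves $s$. Along it, $\log\sqrt G$ changes at the rate $h(\n,\n)-\n(w)$, and the logarithm of the area element of the level sets at the rate $w\Div\n-\tr_Sh$, where $\tr_S$ is the tangential trace. Since $G$ and the area of a given level set stay bounded above and below,
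\[
[h(\n,\n)]\approx[w]_r,\qquad[\tr_Sh]\approx\kappa[w],\qquad[Z]\approx[w]_r+(\kappa+y)[w].
\]
On the Bryant soliton $(\kappa+y)_r=-\kappa^2/m$, so
\[
[Z]_r\approx[w]_{rr}+(\kappa+y)[w]_r-\tfrac1m\kappa^2[w].
\]
On the other hand, the normal component of \eqref{bianchiZ} says that the right hand side is $\approx\frac12[Z]_r$. Therefore $[Z]\approx0$.

This decay is too fast for a nonnegative supersolution. Namely, let $\zeta=(e^{a(s-s_0)}-1)_+$, where $1<a<1+c$. For large $s_0$ we have $(\partial_t+\Delta-R)\zeta\geq c'\zeta$ in the sense of distributions. Test $\square Z\geq0$ with $\zeta$, cut off at $s=S$, average in time, and let $S\to\infty$. The cutoff error vanishes since $[Z]\approx0$, and we obtain $[Z]=0$ for $s>s_0$.

So there are $t_i\to-\infty$ such that the limit has $Z=0$ on $\{s_0<s<s_0+1\}$ at all times. By (B3) and \eqref{evolZ}, the claim follows.
\end{proof}

The limit is again a fast ancient neck flow, and inherits all the estimates above.

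\begin{claim}[soliton rigidity]\label{claim_rig}
If $h\equiv0$ and $Z\equiv0$, then for all sufficiently negative times the flow is smooth and isometric to the Bryant soliton.
\end{claim}

\begin{proof}
Now \eqref{soliton} holds exactly on $\Reg$, and $G=1-R$. So $\gamma$ is smooth and bounded. We first show that $\gamma\leq0$. Where $G\neq0$, set $\mu=\nabla^2s(\n,\n)=p_0(1+\dot\gamma)$. Using \eqref{bryant}, we get
\[
|\nabla^2s|^2\geq\mu^2+\tfrac1m(R-\mu)^2\geq|P|^2-2(p_1-p_0)p_0\dot\gamma\geq|P|^2-C|\nabla\gamma| .
\]
Where $G=0$, we have $|\nabla^2s|^2\geq1/n=|P|^2$. So on any set $\{s\leq S\}$, equation \eqref{soliton} gives
\[
\Delta\gamma\geq-C|\nabla\gamma|-C|\nabla\gamma|^2 .
\]
Suppose that $\sup\gamma>0$ on a slice as in (B4). Choose $S$ with $\gamma<\frac12\sup\gamma$ on $\{s\geq S\}$. Since $\Delta s+G=1$, for large $K$ we have $\Delta e^{Ks}\geq C|\nabla e^{Ks}|+c$. Thus, for small $\eps$, the function $\tilde\gamma=\gamma+\eps e^{Ks}$ satisfies $\Delta\tilde\gamma\geq\eps'-C|\nabla\tilde\gamma|-2C|\nabla\tilde\gamma|^2$ with $\eps'>0$. So $e^{K'\tilde\gamma}$ is subharmonic for large $K'$. Subtracting a constant and taking the positive part, we get a bounded subharmonic function $u\not\equiv0$ on $\Reg_t\cap\{s\leq S\}$ that vanishes near $\{s=S\}$. But then
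\[
\int\eta_j^2|\nabla u|^2\leq4\int u^2|\nabla\eta_j|^2\to0,
\]
which contradicts the connectedness of $\Reg_t$. Hence $\gamma\leq0$, and in particular
\begin{equation}\label{outer}
s\geq0 .
\end{equation}

By Claim \ref{claim_exp} (exponential asymptotics), conjugating the gradient flows of $s$ and $\bar s$ produces a Bryant end. Let $\Phi$ be the map from Theorem \ref{thm_comp} (comparison principle), and consider
\[
\varphi=\bar s\circ\Phi-s .
\]
This function is bounded below, tends to zero on the end, and satisfies $\square\varphi=\la P,H\ra\geq0$. So $\varphi\geq0$ by (B3).

Suppose that $H\neq0$ somewhere before time $-C_1-1$. Then $\varphi>0$ at all later times. By \eqref{cap} we have $\varphi\geq c>0$ on the cap at some time $t$ as in (B4). Together with \eqref{outer}, this shows that $\Phi_t$ misses a neighborhood of the tip. So the volume form of $S^m$ pulls back to a bounded closed form $\varpi$ on the oriented manifold $\Reg_t$. For large $S$ we get the contradiction
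\[
0\neq\int_{\{s=S\}}\varpi=\lim_{j\to\infty}\int_{\{s\leq S\}}d\eta_j\wedge\varpi=0 .
\]

Thus $\Phi$ is a local isometry on $\Reg$ before time $-C_1-1$. Blowing up its components at any point produces $n$ functions as in (B5). So all points at these times are regular, and $\Phi$ is an isometry.
\end{proof}

Returning to $\X$, the three claims provide times $t_i\to-\infty$ at which the slice is smooth with bounded positive curvature operator, and
\[
-\eps_i\Ric\leq h\leq\eps_i\Ric,\qquad\eps_i\to0 .
\]
Here we used smooth convergence on compact sets, and that the curvature operator of the Bryant soliton only degenerates polynomially. Since $h$ and $\Ric$ both solve the Lichnerowicz heat equation, these conditions are preserved as long as the curvature is bounded. They imply that it remains bounded, because $Z\geq0$ gives $R\geq2\Delta s-1\geq2(1-\eps_i)R-1$. Letting $i\to\infty$, we see that $\X$ is smooth with $h\equiv0$, and then $Z\equiv0$ by \eqref{bianchiZ}. Claim \ref{claim_rig} (soliton rigidity) and forward uniqueness finish the proof.
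\end{proof}

\section{Slow flows and canonical neighborhoods}\label{sec_slow}

We can now complete the proofs of the two theorems about necks.

\begin{proof}[Proof of Theorem \ref{thm_class}]
By Proposition \ref{prop_fast} (fast flows) we may assume that $\X$ is slow. Fix a worldline $q(t)$ along which $\Omega\to0$.

\begin{claim}[inwards bending]\label{claim_bend}
Every limit from Lemma \ref{lem_lin} along $q(t)$, $t\to-\infty$, has $c_1=0$ and $c_2\leq-c<0$. In particular, for each $K$ and all $t\ll0$ the curvature operator is positive within distance $K\sqrt{|t|}$ of $q(t)$.
\end{claim}

\begin{proof}
If $c_1\neq0$, then the linear mode dominates once $\theta$ has decreased by a bounded factor. So \eqref{doubling} would hold at arbitrarily negative times. Hence $c_1=0$.

Let $a_j=\int\chi v\,d\nu_{q;-4^j}$ and $\Omega_j=\Omega(q(-4^j))$. Applying Lemma \ref{lem_lin} (linearization) at the time where the supremum defining $\Omega_j$ is attained, we see that $\Omega_j$ is comparable to $\max_{i\geq j}|a_i|$. The inequality $\square\lambda\geq2R_{0i0l}\Ric_{il}$ and the equation $\square R=2|\Ric|^2$ give
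\[
\square v\geq\big(2/m-O(\omega)\big)Rv^2+2\la\nabla\log R,\nabla v\ra-C|E|^2/R .
\]
The limits of $\Omega_j^{-1}E$ and $\Omega_j^{-1}\nabla v$ vanish. So if $j$ is large and $|a_j|=\max_{i\geq j}|a_i|$, then $a_{j\pm1}=(1+o(1))a_j$ and $a_{j+1}<a_j<a_{j-1}$. This forces $a_j>0$, and shows that $j-1$ has the same maximality property. Since $a_j\to0$, there are arbitrarily large such $j$. Thus $a_j\geq c\,\Omega_j$ for all large $j$.
\end{proof}

\begin{claim}[early times]\label{claim_early}
If $\mathfrak{t}(x_i)\to-\infty$, then $\rho(x_i)\to\infty$, and the flows centered at $x_i$ and rescaled by $\rho(x_i)^{-1}$ subconverge smoothly to the neck or the Bryant soliton.
\end{claim}

\begin{proof}
Choose $r_i\geq\rho(x_i)$ by setting $r_i=\max\{\rho(x_i),1\}$, and let $q^i$ be a point from Lemma \ref{lem_scale} (cylindrical scale) with $\Omega(q^i)\leq\delta$ and $\theta(q^i)$ comparable to $r_i^2$. Fix a large dimensional constant $K$. Let $t_i\leq\mathfrak{t}(q^i)$ be maximal such that $d(q(t),q^i(t))\leq K\sqrt{|t|}$ for all $t\leq t_i$. Then $\Omega(q^i(t_i))$ is comparable to $\Omega(q(t_i))$, which tends to zero.

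If $|t_i|/\theta(q^i)$ is bounded, then $\Omega(q^i)\to0$ and $r_i\to\infty$, and the limit at scale $r_i$ is the neck. Otherwise, the distance equals $K\sqrt{|t_i|}$ at time $t_i$. So by Claim \ref{claim_bend} (inwards bending) the linearization at $q^i(t_i)$ has $c_1\neq0$. Hence \eqref{doubling} holds on this worldline once $\theta$ has decreased by a bounded factor. Lemma \ref{lem_three} (persistence of the linear mode) gives
\[
\Omega(q^i_a)\leq Ca^{-2/5}\qquad\textrm{for }1\leq a\leq|t_i|/\theta(q^i).
\]
Thus the limit at scale $r_i$ is the neck or is fast, and in the second case it is the Bryant soliton. Since $\Omega(q(t_i))\geq c|t_i|^{-1/5}$, we also get $\theta(q^i)\geq c|t_i|^{1/2}$, so again $r_i\to\infty$.

In both cases $r_i=\rho(x_i)$ for large $i$. So the base point of the limit has $\rho=1$, and is regular. By pseudolocality the convergence is smooth up to the final time.
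\end{proof}

Hence, for $t\leq-T$, the flow is smooth with bounded curvature, has uniformly positive isotropic curvature, and satisfies $|\nabla R^{-1/2}|\leq C$. Let $\ell$ be the negative part of the lowest eigenvalue of $\Rm$, and let $d$ be the distance from $q(t)$. By the two claims, $\ell$ can only be positive at points where $\omega=o(1)$ and $d\gg\sqrt{|t|}$, as $T\to\infty$. At such a point $\tilde\Rm=\Rm+\ell I\geq0$ annihilates a bivector close to $e\wedge e'$ for some unit vector $e'\perp e$. Since
\[
Q(\Rm)=Q(\tilde\Rm)-2\ell\Ric(\tilde\Rm)\wedge g+\ell^2Q(I),
\]
we get $\square\ell\leq(1+o(1))\ell/\theta$.

By \cite[Lemma 8.3]{Per1}, the function $d-C\sqrt{|t|}$ is a supersolution there for large $C$. Using also $R\geq c/d^2$, we infer that $\zeta=R^{5/4}(d-C\sqrt{|t|})$ satisfies $\square\zeta\geq(5/4-o(1))\zeta/\theta$ in the barrier sense. Now $\ell/\zeta\leq Cd^{-1/2}$ tends to zero as $d+|t|\to\infty$, and cannot have a positive maximum. So $\ell\equiv0$.

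We have shown that for $t\leq-T$ the flow is a $\kappa$-solution with uniformly positive isotropic curvature. By \cite{BN,BDNS}, such a solution is the Bryant soliton, or a quotient of the sphere, the neck or Perelman's oval. Among these, only the oval itself is a slow ancient neck flow. Forward uniqueness finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_can}]
As in \cite{Has}, we argue by contradiction, and consider counterexamples $y_i\to x$. There are scales $r_i\to0$ such that the flows centered at $y_i$ and rescaled by $r_i^{-1}$ converge to the shrinking neck. So $\Nash_{y_i}(\tau r_i^2)\to\Nash_{\mathrm{neck}}$ for every $\tau>0$, and hence $0<\rho(y_i)=o(r_i)$.

Between the scales $\rho(y_i)$ and $r_i$ the entropy varies by at most $\delta_0+o(1)$. So, by the proof of Lemma \ref{lem_scale} (cylindrical scale), the flows rescaled by $\rho(y_i)^{-1}$ subconverge to an ancient neck flow whose base point has $\rho=1$. This limit is not the oval, since otherwise $M$ would acquire positive curvature operator and shrink to a round point \cite{BW}. By Theorem \ref{thm_class} (ancient neck flows) it is the Bryant soliton or the neck, and since $\rho=1$ the neck is not yet extinct at time $0$. So the limit has bounded curvature and positive scalar curvature up to time $0$, and by pseudolocality the convergence is smooth up to that time. Thus $R(y_i)$ is comparable to $\rho(y_i)^{-2}\to\infty$, and the rescaled flow at $y_i$ is $\eps$-close to the limit for large $i$. This contradiction proves the theorem.
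\end{proof}

\begin{thebibliography}{CHHW22}

\bibitem[App17]{App} A.~Appleton, \emph{A family of non-collapsed steady Ricci solitons in even dimensions greater or equal to four}, arXiv:1708.00161.

\bibitem[Bam20a]{Bam1} R.~Bamler, \emph{Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093.

\bibitem[Bam20b]{Bam3} R.~Bamler, \emph{Structure theory of non-collapsed limits of Ricci flows}, arXiv:2009.03243.

\bibitem[Bam23]{Bam2} R.~Bamler, \emph{Compactness theory of the space of super Ricci flows}, Invent. Math. 233 (2023).

\bibitem[BB15]{BB} R.~Bamler and S.~Brendle, \emph{A comparison principle for solutions to the Ricci flow}, Math. Res. Lett. 22 (2015).

\bibitem[BL25]{BL1} R.~Bamler and Y.~Lai, \emph{Classification of ancient cylindrical mean curvature flows and the Mean Convex Neighborhood Conjecture}, arXiv:2512.24524.

\bibitem[BL26]{BL2} R.~Bamler and Y.~Lai, \emph{Cylindrical Ricci flows and the PDE-ODI principle}, arXiv:2611.29246.

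\bibitem[BW08]{BW} C.~B\"ohm and B.~Wilking, \emph{Manifolds with positive curvature operators are space forms}, Ann. of Math. 167 (2008).

\bibitem[Bre11]{Bre} S.~Brendle, \emph{Uniqueness of gradient Ricci solitons}, Math. Res. Lett. 18 (2011).

\bibitem[BDNS23]{BDNS} S.~Brendle, P.~Daskalopoulos, K.~Naff and N.~Sesum, \emph{Uniqueness of compact ancient solutions to the higher-dimensional Ricci flow}, J. Reine Angew. Math. 795 (2023).

\bibitem[BN23]{BN} S.~Brendle and K.~Naff, \emph{Rotational symmetry of ancient solutions to the Ricci flow in higher dimensions}, Geom. Topol. 27 (2023).

\bibitem[CL26]{CL} P.-Y.~Chan and Y.~Lai, \emph{Uniqueness of the Bryant soliton via the positive mass theorem}, arXiv:2611.31081.

\bibitem[CHH22]{CHH} K.~Choi, R.~Haslhofer and O.~Hershkovits, \emph{Ancient low-entropy flows, mean-convex neighborhoods, and uniqueness}, Acta Math. 228 (2022).

\bibitem[CHHW22]{CHHW} K.~Choi, R.~Haslhofer, O.~Hershkovits and B.~White, \emph{Ancient asymptotically cylindrical flows and applications}, Invent. Math. 229 (2022).

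\bibitem[C+07]{Chow} B.~Chow et al., \emph{The Ricci flow: techniques and applications. Part I}, Amer. Math. Soc., 2007.

\bibitem[CH97]{ChH} B.~Chow and R.~Hamilton, \emph{Constrained and linear Harnack inequalities for parabolic equations}, Invent. Math. 129 (1997).

\bibitem[CM21]{CM} T.~Colding and W.~Minicozzi, \emph{Singularities of Ricci flow and diffeomorphisms}, arXiv:2109.06240.

\bibitem[FL25a]{FL1} H.~Fang and Y.~Li, \emph{On the structure of noncollapsed Ricci flow limit spaces}, arXiv:2510.12398.

\bibitem[FL25b]{FL2} H.~Fang and Y.~Li, \emph{Strong uniqueness of tangent flows at cylindrical singularities in Ricci flow}, arXiv:2510.20320.

\bibitem[Has24]{Has} R.~Haslhofer, \emph{On $\kappa$-solutions and canonical neighborhoods in 4d Ricci flow}, J. Reine Angew. Math. 811 (2024).

\bibitem[Heb26]{Heb} A.~G.~Hebbar, \emph{$\kappa$-solutions with the round cylinder as an asymptotic shrinker}, arXiv:2605.14905.

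\bibitem[Law25]{Law} M.~Law, \emph{On steady and expanding Ricci solitons with asymptotic symmetries}, arXiv:2505.20576.

\bibitem[LT22]{LT} M.-C.~Lee and L.-F.~Tam, \emph{Rigidity of Lipschitz map using harmonic map heat flow}, arXiv:2207.11017.

\bibitem[LW21]{LW} Y.~Li and B.~Wang, \emph{Rigidity of the round cylinders in Ricci shrinkers}, arXiv:2108.03622.

\bibitem[Per02]{Per1} G.~Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem[Per03]{Per2} G.~Perelman, \emph{Ricci flow with surgery on three-manifolds}, arXiv:math/0303109.

\bibitem[ZZ22]{ZZ} Z.~Zhao and X.~Zhu, \emph{Rigidity of the Bryant Ricci soliton}, arXiv:2212.02889.

\end{thebibliography}
\end{document}
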